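\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\title[Stationary measures and Fatou sets]{Stationary measures and Fatou sets of large automorphism groups of compact complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a non-elementary group of automorphisms of a compact complex surface $X$, possibly without parabolic elements. We sharpen Roda's classification of ergodic stationary measures. A hyperbolic measure is finitely supported, or lives on a totally real analytic surface, or is the unique absolutely continuous hyperbolic measure. Any other measure forces $\Gamma$ to be locally non-discrete. If $X$ is not rational, we also prove that the Fatou set of $\Gamma$ is empty and that a generic orbit is dense. For these surfaces this answers a question of Cantat and Dujardin.
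\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper combines complex analysis with commutator estimates to sharpen the classification of stationary measures on compact complex surfaces.

\subsection{Main theorems and background}

\begin{theorem}\label{main}
Let $X$ be a compact complex surface and $\mu$ a finitely supported probability measure on $\aut(X)$. Suppose that $\Gamma=\langle\supp\mu\rangle$ is non-elementary and preserves no algebraic curve. Let $\nu$ be an ergodic $\mu$-stationary probability measure whose Lyapunov exponents have non-negative sum. Then $\nu$ is $\Gamma$-invariant, and one of the following holds.
\begin{enumerate}
\item $\nu$ is finitely supported.
\item $\nu$ is $\Gamma$-hyperbolic and lives on a totally real analytic surface. More precisely, there are a real analytic surface $\Sigma$ with finitely many components, an analytic action of $\Gamma$ on $\Sigma$, and an equivariant totally real analytic immersion $\Sigma\to X$ which maps an invariant absolutely continuous probability measure to $\nu$.
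\item $\nu$ is $\Gamma$-hyperbolic and absolutely continuous, and it is the only ergodic invariant probability measure with these two properties. If $X$ is not rational, then $\supp\nu=X$.
\item $\nu$ is neutral, and $\Gamma$ is non-discrete near $\nu$-almost every point.
\end{enumerate}
If $\nu$ is hyperbolic, then one of the first three alternatives holds.
\end{theorem}

\begin{theorem}\label{fatou}
Let $X$ be a compact complex surface which is not rational, and let $\Gamma<\aut(X)$ be any non-elementary subgroup. Then the Fatou set of $\Gamma$ is empty, and the points with dense $\Gamma$-orbit form a dense $G_\delta$ subset of $X$.
\end{theorem}

A group is \emph{non-elementary} if its image in $GL(H^2(X;\Z))$ contains a non-Abelian free group. In that case $X$ is projective, and it is either rational or a blow-up of an Abelian, K3 or Enriques surface \cite{CDsurvey}. The last three carry a canonical invariant volume, so the condition on the exponents only matters for rational surfaces.

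The measure $\nu$ is \emph{stationary} if $\sum_f\mu(f)f_*\nu=\nu$, and \emph{hyperbolic} if its exponents satisfy $\lambda^+>0>\lambda^-$. We call an ergodic invariant measure \emph{$\Gamma$-hyperbolic} if it is hyperbolic for some finitely supported probability measure whose support generates $\Gamma$. We call it \emph{neutral} if it is the projection of a $\Gamma$-invariant probability measure on the projectivized tangent bundle $\PP(TX)$. The group is \emph{non-discrete near $x$} if a sequence in $\Gamma\setminus\{\id\}$ converges to the identity uniformly on a neighbourhood of $x$. Its \emph{Fatou set} is the largest open set on which it is locally equicontinuous.

\begin{corollary}\label{discrete}
Let $X$ and $\mu$ be as in Theorem \ref{main}, with $X$ not rational. Suppose that there is no point near which $\Gamma$ is non-discrete. Then every ergodic stationary measure is hyperbolic, the canonical volume is ergodic, and in alternative (3) the measure $\nu$ is the canonical volume.
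\end{corollary}

The closest earlier result is the theorem of Roda \cite{Ro}, which rests on the work of Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR}. Under the hypotheses of Theorem \ref{main}, and for hyperbolic $\nu$, she proves invariance and a trichotomy. Her second alternative says that the stable and unstable conditional measures live on jointly integrable real curves, and her third says that $\nu$ is absolutely continuous. We take this theorem as an input. The new points are the analytic surface in (2), uniqueness and full support in (3), and the non-discreteness in (4). Invariance in the non-hyperbolic case is due to Crauel \cite{Cr}.

When $\Gamma$ contains a parabolic element, Cantat and Dujardin classify the invariant measures \cite{CDinv} and show that those with Zariski dense support are hyperbolic \cite{CDhyp}. Their proofs use the genus one fibrations attached to parabolic elements. Rigidity and ergodicity are also known under expansion hypotheses \cite{DK,BEFR,BZ}, and Nerri\`ere \cite{Ne} has adapted Roda's theorem to polynomial automorphisms of $\C^2$.

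In \cite[\S1.4]{CDhyp}, Cantat and Dujardin ask whether a non-elementary group without parabolic elements has a dense orbit, and whether it acts ergodically. They point to Fatou components as a possible obstruction. Theorem \ref{fatou} settles the first question for all non-rational surfaces, and its proof does not use \cite{Ro}. The theorem fails for cyclic groups of positive entropy, even on projective K3 surfaces \cite{Cao}.

One would like to prove more: that alternative (4) never holds for a measure with Zariski dense support, and that on a non-rational surface the measure in (3) is always the canonical volume. We do not prove these statements. Theorem \ref{fatou} excludes the most natural counterexample, an open set on which $\Gamma$ acts like a dense subgroup of $SU(2)$. Non-discreteness by itself is no contradiction, since it occurs on some K3 surfaces \cite{FT}.

\subsection{Strategy}

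For alternative (2), we reflect each stable and unstable manifold in its real curve and glue these reflections into an anti-holomorphic involution. The gluing uses a version of the Bernstein--Siciak cross theorem \cite{Si} for two curved laminations. Related statements are Journ\'e's lemma \cite{Jo} and Chirka's Hartogs theorem for holomorphic motions \cite{Ch}. Alternative (3) is a Hopf argument, in which the required intersections come from Ahlfors--Nevanlinna currents, in the spirit of \cite{BLS,CD}.

For alternative (4), we observe that a random walk on a free group visits exponentially many elements, while their $1$-jets at a typical point grow subexponentially. The pigeonhole principle then gives elements close to the identity, and iterated commutators converge to it. Similar counting appears in \cite{De,HKR}, and the commutator estimate goes back to Zassenhaus and Ghys \cite{Gh}.

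To prove Theorem \ref{fatou}, we apply this argument at a boundary point of a Fatou component. A Solovay--Kitaev scheme \cite{DN} then extends the component past its boundary.

Sections \ref{sec:prelim} and \ref{sec:tools} contain the background and the tools. Sections \ref{sec:real}--\ref{sec:fatou} contain the four main arguments.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\Gamma$ is non-elementary and $\kappa$ is a K\"ahler form on $X$. An entire curve is a non-constant holomorphic map $\C\to X$.

\subsection{The random dynamical system}

Let $\Omega=(\supp\mu)^\Z$. For $\omega=(f_n)\in\Omega$, put $f^n_\omega=f_{n-1}\circ\dots\circ f_0$ and $F(x,\omega)=(f_0(x),\sigma\omega)$, where $\sigma$ is the shift. If $\nu$ is $\Gamma$-invariant and ergodic, then $m=\nu\times\mu^\Z$ is $F$-invariant and ergodic.

Suppose that $\nu$ is also hyperbolic. We use the following facts from Pesin theory \cite{LQ}, \cite[\S7]{CD}. For $m$-a.e.\ $(x,\omega)$, the manifolds $W^s(x,\omega)$ and $W^u(x,\omega)$ are injectively immersed copies of $\C$. They have parametrizations $\psi^s_{x,\omega}$ and $\psi^u_{x,\omega}$ which send $0$ to $x$, have unit derivative at $0$, and conjugate $F$ to linear maps. For fixed $\omega$, two stable manifolds are equal or disjoint, and so are two unstable manifolds. The local manifolds $W^{s/u}_{loc}$ vary continuously on compact sets of measure close to $1$, and their holonomies are absolutely continuous.

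\subsection{The results of \cite{Ro} and the invariance principle}

\begin{theorem}[\cite{Ro}, Theorem 1.1 and \S2.6]\label{roda}
In the setting of Theorem \ref{main}, suppose that $\nu$ is hyperbolic. Then $\nu$ is invariant, and it is finitely supported or satisfies one of the following.
\begin{itemize}
\item[(R)] For $m$-a.e.\ $(x,\omega)$, the parametrizations can be chosen so that the leafwise measures are equivalent to length on $\psi^u_{x,\omega}(\R)$ and on $\psi^s_{x,\omega}(\R)$. Moreover, for $\nu$-a.e.\ $y$ in some neighbourhood of $x$, if $W^u_{loc}(x,\omega)\cap W^s_{loc}(y,\omega)$ is a single point, then this point lies in $\psi^u_{x,\omega}(\R)\cap\psi^s_{y,\omega}(\R)$.
\item[(C)] $\nu$ is absolutely continuous, and the leafwise measures are equivalent to area on the whole stable and unstable manifolds.
\end{itemize}
\end{theorem}

\begin{theorem}[\cite{Cr,AV}]\label{inv}
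Consider a finitely supported random walk by smooth diffeomorphisms of a compact manifold. A stationary measure whose Lyapunov exponents are all non-negative almost everywhere is invariant.
\end{theorem}

If $\lambda^+=\lambda^-=0$, then any stationary lift of $\nu$ to $\PP(TX)$ has only zero exponents, and such a lift exists by compactness. Theorem \ref{inv} therefore gives
\begin{equation}\label{zero}
\lambda^+=\lambda^-=0\quad\Longrightarrow\quad \nu\text{ is neutral.}
\end{equation}

\subsection{Green currents}

We recall some facts from \cite{DS} and \cite[\S\S2, 5]{Ca}. An automorphism $f$ is loxodromic if the spectral radius $\lambda_f$ of $f^*$ on $H^{1,1}(X;\R)$ is larger than $1$. There is then a closed positive $(1,1)$-current $T_f$ of mass $1$ with $f^*T_f=\lambda_fT_f$. It has continuous local potentials, its class is nef and isotropic, and it is the only closed positive current in this class. Hence, for every closed positive current $T$,
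\begin{equation}\label{attract}
\lambda_f^{-n}(f^n)^*T\longrightarrow \frac{[T]\cdot[T_{f^{-1}}]}{[T_f]\cdot[T_{f^{-1}}]}\,T_f .
\end{equation}
The current $g^*T_f$ is a positive multiple of $T_{g^{-1}fg}$. The group $\Gamma$ contains loxodromic elements and fixes no isotropic line \cite{CDsurvey}.

Let $\Pi$ be the span of the classes $[T_f]$ with $f\in\Gamma$ loxodromic. It is $\Gamma$-invariant and contains a class of positive square, so $\Pi^\perp$ is negative definite. Let $D$ be the union of the irreducible curves with class in $\Pi^\perp$.

\begin{lemma}\label{null}
The set $D$ is empty or is a $\Gamma$-invariant curve with negative definite intersection matrix. A closed positive current with class in $\Pi^\perp$ is a non-negative combination of the components of $D$.
\end{lemma}

\begin{proof}
A linear relation between the classes of these curves equates two effective classes with no common component. Their common value has non-negative square, so it vanishes, and the relation is trivial. This proves the first claim.

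For the second, write the Siu decomposition $T=\sum a_i[C_i]+T'$. The class of $T'$ is nef, since $T'$ charges no curve. Each term has non-negative intersection with each $[T_f]$, so each term lies in $\Pi^\perp$. Thus $T'=0$ and $C_i\subset D$ whenever $a_i>0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec:breakdown}

We prove Theorem \ref{main} here, assuming four propositions which are proved later.

If $\nu$ is hyperbolic, Theorem \ref{roda} applies. Otherwise the condition $\lambda^++\lambda^-\ge0$ forces $\lambda^-\geq0$, so $\nu$ is invariant by Theorem \ref{inv}. In that case consider the symmetrized measure $\mu'(g)=\frac12(\mu(g)+\mu(g^{-1}))$. Invariance gives $\int\log|\det Dg^{-1}|\,d\nu=-\int\log|\det Dg|\,d\nu$, so the exponents of $\nu$ for $\mu'$ have sum zero. Either Theorem \ref{roda} applies to $\mu'$, or $\nu$ is neutral by \eqref{zero}.

So $\nu$ is invariant, and it is finitely supported, or of type (R) or (C) for $\mu$ or $\mu'$, or neutral. The first case is alternative (1).

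\subsubsection{Alternative 2}

\begin{proposition}\label{real}
A measure of type (R) satisfies alternative (2).
\end{proposition}

\subsubsection{Alternative 3}

\begin{proposition}\label{unique}
In the setting of Theorem \ref{main}, at most one ergodic $\Gamma$-invariant probability measure is absolutely continuous and $\Gamma$-hyperbolic.
\end{proposition}

\begin{proposition}\label{closed}
Let $X$ be an Abelian, K3 or Enriques surface. If a closed $\Gamma$-invariant set contains an entire curve which is not contained in $D$, then it is equal to $X$.
\end{proposition}

Let $\nu$ be of type (C). Uniqueness is Proposition \ref{unique}. If $X$ is not rational, then it is minimal and $D=\emptyset$, because there is no invariant curve. The support of $\nu$ contains almost every unstable manifold, so it equals $X$ by Proposition \ref{closed}.

\subsubsection{Alternative 4}

\begin{proposition}\label{small}
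Let $H<\aut(X)$ be a free group of rank two which preserves a probability measure $\hat\nu$ on $\PP(TX)$, and let $\nu$ be the projection of $\hat\nu$. For $\nu$-a.e.\ $x$ there are a neighbourhood of $x$ and non-commuting pairs $a_j,b_j\in H$ such that $a_j^{\pm1}$ and $b_j^{\pm1}$ converge uniformly to the identity on this neighbourhood.
\end{proposition}

For neutral $\nu$, apply this to a free subgroup of $\Gamma$. This completes the proof of Theorem \ref{main}.\qed

\begin{proof}[Proof of Corollary \ref{discrete}]
The exponents have sum zero. They cannot both vanish, by \eqref{zero} and Proposition \ref{small}. So every ergodic stationary measure is hyperbolic.

By absolute continuity, the unstable leafwise measures of the volume are absolutely continuous with respect to area. They are also the leafwise measures of its ergodic components, because backward Birkhoff averages are constant along unstable manifolds. Hence almost every component is of type (C), and Proposition \ref{unique} shows that these components coincide.
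\end{proof}

\section{Tools required for the proof of Theorem \ref{main}}\label{sec:tools}

\subsection{Maps close to the identity}

Fix a holomorphic chart, and let $B_R$ be the Euclidean ball of radius $R$ about its origin. For $g\in\aut(X)$ put
\[
\|g\|_R=\max\Big(\sup_{z\in B_R}|g(z)-z|,\ \sup_{z\in B_R}|g^{-1}(z)-z|\Big).
\]
This is taken to be infinite if one of the images leaves the chart.

\begin{lemma}\label{comm}
Let $0<\delta<R$.
\begin{enumerate}
\item If $\sum_i\|g_i\|_R\le\delta$, then $\|g_1\cdots g_n\|_{R-\delta}\le\sum_i\|g_i\|_R$.
\item If $\|g\|_R,\|h\|_R\le\delta/8$, then $\|[g,h]\|_{R-\delta}\le4\|g\|_R\|h\|_R/\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is the triangle inequality. For the second, take $y\in B_{R-\delta}$ and put $z=(hg)^{-1}y$. The points $z,gz,hz$ lie in $B_{R-\delta/2}$. On this ball $u=g-\id$ and $v=h-\id$ have derivatives bounded by $2\|g\|_R/\delta$ and $2\|h\|_R/\delta$. Now
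\[
[g,h](y)-y=gh(z)-hg(z)=\big(u(hz)-u(z)\big)-\big(v(gz)-v(z)\big),
\]
which gives the bound. The same estimate holds for $[g,h]^{-1}=[h,g]$.
\end{proof}

\subsection{Entire curves}

The current used in the next proof is the Ahlfors--Nevanlinna current; see \cite[\S8]{CD}.

\begin{proposition}\label{entire}
Let $\psi$ be an entire curve which is not contained in $D$.
\begin{enumerate}
\item There is a loxodromic $f\in\Gamma$ with $\psi^*T_f\neq0$.
\item For every loxodromic $f\in\Gamma$, the support of $T_f$ lies in the closure of $\Gamma\psi(\C)$.
\item Let $S$ be a closed positive $(1,1)$-current with continuous local potentials on an open subset of $X$. If $T_f\wedge S\neq0$ for some loxodromic $f\in\Gamma$, then $(g\circ\psi)^*S\neq0$ for some $g\in\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $R>1$ put
\[
\rho_R(\zeta)=\log^+\frac{R}{\max(1,|\zeta|)},\qquad A(R)=\int_{|\zeta|<R}\psi^*\kappa,\qquad \tau(R)=\int\rho_R\,\psi^*\kappa .
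\]
Then $d\tau/d\log R=A$ and $\tau\to\infty$. We have $A(R)\log R=o(\tau(R)^2)$ along some sequence $R\to\infty$, since otherwise integrating the derivative of $-1/\tau$ would give $-1/\tau\to+\infty$. Along this sequence, the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\int|d\rho_R|\,\|\psi'\|\le C\big(A(R)\log R\big)^{1/2}=o(\tau(R)),
\end{equation}
where the integral is with respect to area on $\C$. Let $T$ be a limit along this sequence of the currents $\alpha\mapsto\tau(R)^{-1}\int\rho_R\psi^*\alpha$. It is positive, has mass $1$, and is supported in the closure of $\psi(\C)$. It is closed by \eqref{cs}.

We claim that, for $S$ as in (3),
\begin{equation}\label{miss}
\psi^*S=0\quad\Longrightarrow\quad T\wedge S=0 .
\end{equation}
Let $\chi$ be a test function supported in an open set where $S=dd^cu$. If $\psi^*S=0$, then $\int(u\circ\psi)\,dd^c(\rho_R\,\chi\circ\psi)=0$. Expand the derivative and divide by $\tau(R)$. The mixed terms tend to $0$ by \eqref{cs}. So does the term containing $dd^c\rho_R$, which has bounded mass. The remaining term tends to $\langle T,u\,dd^c\chi\rangle=\langle T\wedge S,\chi\rangle$. This proves \eqref{miss}.

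Let $C$ be a component of $D$, defined by a section $s$ with $\|s\|\le1$ of a Hermitian line bundle with curvature form $\Theta$. The measure $dd^c\rho_R$ is the difference of the uniform measures on $|\zeta|=R$ and $|\zeta|=1$. So the Poincar\'e--Lelong formula gives
\[
\int\rho_R\psi^*\Theta\ \ge\ -\int\log\|s\circ\psi\|\,dd^c\rho_R\ \ge\ -O(1),
\]
and $[T]\cdot[C]\ge0$. If $[T]$ belonged to $\Pi^\perp$, Lemma \ref{null} would give $[T]^2\ge0$, which is impossible. Hence $[T]\cdot[T_h]>0$ for some loxodromic $h\in\Gamma$. Together with \eqref{miss}, this proves (1).

Let $\mathcal C$ be the closure of $\{c\,g^*T:c>0,\ g\in\Gamma\}$. By \eqref{attract} it contains $T_{h^{-1}}$. Given a loxodromic $f\in\Gamma$, choose $g\in\Gamma$ such that $g^*[T_{h^{-1}}]$ is not proportional to $[T_{f^{-1}}]$. These two classes have positive intersection by the Hodge index theorem, so $T_f\in\mathcal C$ by \eqref{attract} again. This proves (2).

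Finally, the product with $S$ is continuous under weak convergence of closed positive currents, because $S$ has continuous potentials. So in (3) we have $g^*T\wedge S\neq0$ for some $g\in\Gamma$. Applying \eqref{miss} to $g_*S$ gives $(g^{-1}\circ\psi)^*S\ne0$.
\end{proof}

\subsection{A cross theorem for laminations}

Let $\D$ be the unit disc and $\Delta_\rho=\{|z|<\rho,\ |w|<\rho\}$. If $u:\D\to\D\setminus\{0\}$ is holomorphic, Harnack's inequality for $-\log|u|$ gives
\begin{equation}\label{harnack}
|u(0)|^{5/4}\le|u(w)|\le|u(0)|^{4/5}\qquad\text{for }|w|\le1/9 .
\end{equation}

\begin{proposition}\label{cross}
Let $E,E'\subset\R$ be measurable sets which contain $0$ and have density $1$ at $0$. For $a\in E$ and $b\in E'$, let $v_a,h_b:\D\to\frac12\D$ be holomorphic, with $v_a(0)=a$, $h_b(0)=b$ and $v_0=h_0=0$. Suppose that the graphs $\cV_a=\{z=v_a(w)\}$ are pairwise disjoint, and that the graphs $\cH_b=\{w=h_b(z)\}$ are pairwise disjoint.

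Let $\varphi$ be a bounded function on the union of all these graphs which is holomorphic on each of them. Then there are $r,\rho>0$ with $r^{4/5}<\rho<1/9$, and a holomorphic function on $\Delta_\rho$ which agrees with $\varphi$ on $\cV_a\cap\Delta_\rho$ and on $\cH_b\cap\Delta_\rho$ whenever $|a|,|b|\le r$.
\end{proposition}

\begin{proof}
Assume $|\varphi|\le1$, and put $s=1/9$ and $L=2/s=18$. We take $r$ small and consider only parameters in $[-r,r]$. By \eqref{harnack}, $|v_a|$ and $|h_b|$ are at most $r^{4/5}\le s/2$ on the closed disc of radius $s$. By Rouch\'e's theorem, $\cV_a$ and $\cH_b$ meet at exactly one point of $\Delta_s$. By the Cauchy estimates, $\frac12\le|1-v_a'h_b'|\le2$ at that point.

\emph{The nodes.} The set $E\cap[-r,r]$ has length at least $r$. So we can choose $a_1,a_2,\dots$ in it inductively, with $|a_m-a_i|\ge r/(2m)$ for $i<m$. Let $k\le m$, and suppose that $p$ of the points $a_1,\dots,a_m$ lie to the left of $a_k$. Then
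\[
\prod_{i\le m,\ i\ne k}|a_k-a_i|\ge\Big(\frac r{2m}\Big)^{m-1}p!\,(m-1-p)!\ge\Big(\frac r{4m}\Big)^{m-1}(m-1)!\ge\Big(\frac r{11}\Big)^{m-1}.
\]
Write $v_i=v_{a_i}$ and $K=(11/r)^{5/4}$. By \eqref{harnack},
\begin{equation}\label{sep}
\prod_{i\le m,\ i\ne k}|v_k(w)-v_i(w)|\ge K^{-(m-1)}\qquad\text{for }|w|\le s .
\end{equation}
Choose $b_1,b_2,\dots\in E'$ in the same way, and write $h_j=h_{b_j}$. Let $p_{kl}$ be the intersection point of $\cV_{a_k}$ and $\cH_{b_l}$ in $\Delta_s$. Put
\[
P_m=\prod_{i\le m}(z-v_i(w)),\qquad Q_n=\prod_{j\le n}(w-h_j(z)),\qquad P_0=Q_0=1 .
\]
The function $P_iQ_j$ is non-zero at $p_{kl}$ exactly when $i<k$ and $j<l$. So there are unique constants $c_{ij}$, for $i,j\ge0$, such that
\begin{equation}\label{newton}
\varphi(p_{kl})=\sum_{i,j}c_{ij}\,(P_iQ_j)(p_{kl})\qquad\text{for all }k,l .
\end{equation}

\emph{Residues.} For $m,n\ge1$, let $J_{mn}$ be the Jacobian determinant of $(P_m,Q_n)$. For a function $u$ defined at the points $p_{kl}$, put
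\[
R_{mn}(u)=\sum_{k\le m,\ l\le n}\frac{u(p_{kl})}{J_{mn}(p_{kl})}.
\]
If $u$ is holomorphic on each vertical graph, the residue theorem in one variable gives
\begin{equation}\label{res}
R_{mn}(u)=\sum_{k\le m}\frac1{2\pi i}\oint_{|w|=s}\frac{u(v_k(w),w)\,dw}{Q_n(v_k(w),w)\prod_{i\le m,\,i\ne k}(v_k(w)-v_i(w))}.
\end{equation}
With \eqref{sep}, this gives $|R_{mn}(\varphi)|\le(2K)^mL^n$. Using the horizontal graphs instead gives $|R_{mn}(\varphi)|\le L^m(2K)^n$. Taking the geometric mean of the two bounds, we get
\begin{equation}\label{mean}
|R_{mn}(\varphi)|\le M^{m+n},\qquad M=6\sqrt K=6\,(11/r)^{5/8}.
\end{equation}

If $u$ is holomorphic on $\D^2$, then \eqref{res} is what one gets by integrating first in $z$ in
\[
\frac1{(2\pi i)^2}\int_{|z|=|w|=s}\frac{u\,dz\,dw}{P_mQ_n}.
\]
Hence $|R_{m+1,n+1}(P_iQ_j)|\le4L^{(m-i)+(n-j)}$ for $i\le m$ and $j\le n$. Also $R_{m+1,n+1}(P_mQ_n)$ is the value of $(1-v_{m+1}'h_{n+1}')^{-1}$ at $p_{m+1,n+1}$, so its modulus is at least $1/2$. Applying $R_{m+1,n+1}$ to \eqref{newton}, we obtain
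\[
|c_{mn}|\le2M^{m+n+2}+8\sum_{\substack{i\le m,\ j\le n\\(i,j)\ne(m,n)}}|c_{ij}|\,L^{(m-i)+(n-j)}.
\]
For small $r$ we have $(1-L/M)^{-2}\le17/16$. Induction on $m+n$ then gives $|c_{mn}|\le4M^{m+n+2}$.

\emph{Convergence.} Put $\rho=1/(4M)$. Since $5/8<4/5$, we have $r^{4/5}<\rho$ for small $r$. On $\Delta_\rho$, each factor of $P_i$ and of $Q_j$ has modulus at most $1/(2M)$. So $\sum c_{ij}P_iQ_j$ converges uniformly on $\Delta_\rho$.

The sum agrees with $\varphi$ at the points $p_{kl}$, and these lie in a compact subset of $\Delta_\rho$. By the identity theorem, it agrees with $\varphi$ on each $\cV_{a_k}\cap\Delta_\rho$ and each $\cH_{b_l}\cap\Delta_\rho$. Any other graph with parameter in $[-r,r]$ crosses infinitely many of these, at distinct points of the same compact set. So the identity theorem applies to it as well.
\end{proof}

\section{Proof of Proposition \ref{real}}\label{sec:real}

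\subsection{Outline}
Complex conjugation of the parameter defines a reflection of each stable and unstable manifold. Joint integrability says that these reflections agree where the manifolds cross. Proposition \ref{cross} extends them to an involution, and $\Sigma$ is the analytic continuation of its fixed set.

\subsection{The local surface}

Fix a typical $\omega$ and drop it from the notation. By Lusin's theorem there is a compact set $\Lambda$ of typical points, with $\nu(\Lambda)>0$, having the following properties:
\begin{itemize}
\item $\psi^u_y$, $\psi^s_y$ and the local manifolds depend continuously on $y\in\Lambda$;
\item the neighbourhoods in (R) contain balls of a fixed radius;
\item $\Lambda$ is the support of $\nu|_\Lambda$.
\end{itemize}
The leafwise measures are equivalent to length. So we can choose $x_0\in\Lambda$ such that the sets $\{t\in\R:\psi^u_{x_0}(t)\in\Lambda\}$ and $\{t\in\R:\psi^s_{x_0}(t)\in\Lambda\}$ have density $1$ at $0$.

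For a small $\epsilon>0$, take holomorphic coordinates $(z,w)\in\Delta_2$ in which $\psi^u_{x_0}(\epsilon t)=(t,0)$ and $\psi^s_{x_0}(\epsilon t)=(0,t)$. For $y\in\Lambda$ near $x_0$, the local unstable and stable manifolds of $y$ contain a horizontal graph $\cH(y)$ and a vertical graph $\cV(y)$ over $\D$. These graphs are close to the axes. The \emph{reflections}
\[
\psi^u_y(t)\mapsto\psi^u_y(\bar t),\qquad\psi^s_y(t)\mapsto\psi^s_y(\bar t)
\]
are anti-holomorphic maps from $\cH(y)$ and $\cV(y)$ to $\Delta_2$.

For $y,y'\in\Lambda$ near $x_0$, the manifolds $W^u_{loc}(y)$ and $W^s_{loc}(y')$ meet in a single point, namely $\cH(y)\cap\cV(y')$. By (R), both reflections fix this point for almost every pair $(y,y')$. This condition is closed and $\Lambda=\supp\nu|_\Lambda$, so it holds for every pair near $x_0$.

Let $E$ be the set of small real $a$ with $(a,0)\in\Lambda$, and let $E'$ be the set of small real $b$ with $(0,b)\in\Lambda$. Put $\cV_a=\cV((a,0))$ and $\cH_b=\cH((0,b))$. Within each family the graphs are disjoint, because two graphs which meet lie in the same leaf and therefore coincide. So the reflections define a single map on the union of these graphs. Apply Proposition \ref{cross} to the complex conjugates of its two coordinates. We get an anti-holomorphic map $\iota:\Delta_\rho\to\C^2$ which agrees with the reflections on $\cV_a$ and $\cH_b$ for $|a|,|b|\le r$.

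We have $\iota(0)=0$. Near $0$, the holomorphic map $\iota^2$ is the identity on infinitely many graphs $\cV_a$ with $a\to0$, so $\iota^2=\id$. The fixed set of an anti-holomorphic involution is a totally real analytic surface. Let $\Sigma_0$ be a small disc about $x_0$ in this surface.

Let $y\in\Lambda$ be close to $x_0$. The graph $\cH(y)$ crosses the graphs $\cV_a$, $|a|\le r$, at infinitely many points in a compact subset of $\Delta_\rho$. Both $\iota$ and the reflection of $\cH(y)$ fix these points, so the two maps agree on $\cH(y)\cap\Delta_\rho$. The same holds for $\cV(y)$. Thus there is a neighbourhood $\Lambda'$ of $x_0$ in $\Lambda$ such that $\Sigma_0$ contains each $y\in\Lambda'$, together with arcs of $\psi^u_y(\R)$ and $\psi^s_y(\R)$ of uniform size. Note that $\nu(\Lambda')>0$.

The measure $\nu|_{\Lambda'}$ on $\Sigma_0$ therefore has two disintegrations into measures which are absolutely continuous with respect to length on arcs. The tangents of the two families of arcs lie in two transverse cones. A finite measure on $\R^2$ with this property, that is, with two independent Alberti representations, is absolutely continuous \cite[Lemma 3.1]{DMR}. So $\nu|_{\Lambda'}$ is absolutely continuous with respect to area on $\Sigma_0$.

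\subsection{The global surface}

Let $\mathcal S$ be the space of germs of totally real analytic surfaces in $X$, with its \'etale topology. It is Hausdorff by the identity theorem. Each component is a real analytic surface immersed in $X$, and it is second countable because it carries the pulled-back Riemannian metric. The group $\Gamma$ acts on $\mathcal S$.

By ergodicity, almost every $x$ lies in $g\Lambda'$ for some $g\in\Gamma$. Assign to $x$ the germ of $g\Sigma_0$ at $x$. The common points of two analytic surfaces at which their germs differ form a set of zero area. So the assigned germ is almost surely independent of $g$, and it depends equivariantly on $x$.

This lifts $\nu$ to an ergodic, invariant, absolutely continuous probability measure on countably many components of $\mathcal S$. The components of positive mass are permuted transitively. They therefore have equal mass and are finite in number. Let $\Sigma$ be their union.\qed

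\section{Proof of Proposition \ref{unique}}\label{sec:unique}

\subsection{Outline}
Given two such measures, we build a current from stable discs of the second. Proposition \ref{entire} shows that a translate of an unstable manifold of the first meets many of these discs. This contradicts Birkhoff's theorem.

\subsection{The Hopf argument}

Suppose that $\nu_1\neq\nu_2$ are two such measures, hyperbolic for $\mu_1$ and $\mu_2$ respectively. For an absolutely continuous invariant measure, the bounded function $\log|\det Df_0|$ is a measurable coboundary, so the exponents have sum zero. Hence Theorem \ref{roda} applies. By Proposition \ref{real}, both measures are of type (C).

Let $\omega$ be distributed according to $\mu_2^\Z$. Let $A_i(\omega)$ be the set of $y\in X$ such that $\frac1n\sum_{k<n}\delta_{f^k_\omega(y)}\to\nu_i$. These two sets are disjoint, and they are saturated by the stable manifolds of $\omega$. Both measures are $\Gamma$-invariant and ergodic, so $\nu_i(A_i(\omega))=1$ for almost every $\omega$.

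For the system $(\nu_2,\mu_2)$, let $\varrho(x,\omega)$ be the infimum of the radii $t$ such that $(\psi^s_{x,\omega})^*T_f$ is non-zero on $t\D$ for some loxodromic $f\in\Gamma$. It is finite by Proposition \ref{entire}(1). The group permutes the currents $T_f$ up to scalars, so
\[
\varrho(F^n(x,\omega))=\big\|D_xf^n_\omega|_{E^s}\big\|\,\varrho(x,\omega)\longrightarrow0 ,
\]
where $E^s$ is the stable direction. By recurrence, $\varrho=0$ almost everywhere.

Now fix a typical $\omega$. By (C) and Lusin's theorem, we find coordinates $(z,w)$ in which $\{z=0\}$ is a piece of an unstable manifold, and a compact set $E\subset\C$ of positive area, with the following properties. For $t\in E$, the stable manifold of $(0,t)$ lies in $A_2(\omega)$ and contains a graph $\cH_t=\{w=h_t(z)\}$ with $h_t:\D\to\frac12\D$. These graphs are disjoint and depend continuously on $t$. Finally, there is a loxodromic $f\in\Gamma$ such that $T_f$ has positive mass on $\cH_t\cap\{|z|<1/9\}$ for all $t\in E$. The last property is obtained by shrinking $E$, since $\varrho=0$ and $\Gamma$ is countable.

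On $\{|z|<1/9\}\times\D$ consider the current $S=\int_E[\cH_t]\,dt$, where $dt$ is area. Up to a constant factor, it has the potential $\int_E\log|w-h_t(z)|\,dt$. By \eqref{harnack}, the set of $t$ with $|w-h_t(z)|\le\epsilon$ has area $O(\epsilon^{8/5})$, uniformly in $(z,w)$. So this potential is continuous. Moreover
\[
T_f\wedge S=\int_ET_f\wedge[\cH_t]\,dt\neq0 .
\]

The set $\bigcap_{g\in\Gamma}g^{-1}A_1(\omega)$ has full $\nu_1$-measure. By (C) for $(\nu_1,\mu_1)$, there is an unstable manifold $\psi:\C\to X$ with $\psi(\zeta)$ in this set for almost every $\zeta$. Proposition \ref{entire}(3) gives $g\in\Gamma$ such that $\phi=g\circ\psi$ satisfies $\phi^*S\neq0$. Thus $\phi(\C)$ meets $\cH_t$ for a set of $t$ of positive area.

Since $\phi(\zeta)\in A_1(\omega)$ for almost every $\zeta$, no open piece of $\phi$ lies in any $\cH_t$. Hence only countably many of the graphs $\cH_t$ are tangent to $\phi$; see \cite[Lemma 6.4]{BLS} or \cite{EG}. So some small disc of $\phi$ meets $\cH_t$ transversally for a set of $t$ of positive area. By absolute continuity of the stable holonomy, $\phi(\zeta)\in A_2(\omega)$ for a set of $\zeta$ of positive area. This is a contradiction.\qed

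\section{Proof of Proposition \ref{small}}\label{sec:small}

\subsection{Outline}
We show that the simple random walk on $H$ has zero exponents. A typical word of length $n$ is then almost affine on a ball whose radius decays at a small exponential rate. Counting affine parts gives two non-commuting elements close to the identity, and we take their iterated commutators.

\subsection{Vanishing of the exponents}

Let $\mu_0$ be the uniform measure on two free generators of $H$ and their inverses. By the ergodic decomposition, we may assume that $\hat\nu$ is ergodic. Consider the cocycles $\log(\|Dg\,v\|/\|v\|)$ and $\log|\det Dg|$. Both have mean zero for $\mu_0\times\hat\nu$, because $\hat\nu$ is invariant and $\mu_0$ is symmetric. By Birkhoff's theorem, $0$ is a Lyapunov exponent and the two exponents have sum zero. So both vanish.

Thus for $\nu$-a.e.\ $x$, which we now fix, we have
\[
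\tfrac1n\log\|(D_xf^n_\omega)^{\pm1}\|\to0\quad\text{almost surely.}
\]

\subsection{Counting affine parts}

Fix a finite atlas, and assign to each point a chart which contains a ball of uniform radius about it. In the assigned charts, translated to be centred at the points $f^k_\omega(x)$, the map $f_k$ reads $z\mapsto A_kz+Q_k(z)$. Here $|Q_k(z)|\le C|z|^2$ on a ball of uniform radius. Put $L_k=A_{k-1}\cdots A_0$ and $\epsilon=10^{-3}$. For large $n$, with probability at least $1/2$,
\begin{equation}\label{good}
\|L_k^{\pm1}\|\le e^{\epsilon n}\qquad\text{for all }k\le n .
\end{equation}

Assume \eqref{good} and put $\rho=e^{-4\epsilon n}$. For $z\in B_\rho$, let $z_k$ be the coordinate of $f^k_\omega(z)$, and put $u_k=L_k^{-1}z_k$. As long as $|u_k|\le2\rho$, we have
\[
|u_{k+1}-u_k|\le Ce^{3\epsilon n}|u_k|^2\le4Ce^{-\epsilon n}\rho .
\]
By induction, for large $n$ this holds for all $k<n$, and $|u_n-z|=o(\rho)$. So $f=f^n_\omega$ reads
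\[
f(z)=p+L(z+e(z)),\qquad \sup_{B_\rho}|e|=o(\rho),\qquad\|L^{\pm1}\|\le e^{\epsilon n},
\]
in the untranslated chart assigned to $f(x)$.

Sort these elements $f$ according to this chart, the value of $p$ up to $e^{-6\epsilon n}$, and the value of $L$ up to $e^{-2\epsilon n}$. There are $O(e^{48\epsilon n})$ classes. By Kesten's theorem \cite{Ke}, $\mu_0^{*n}(g)\le(\sqrt3/2)^n$ for all $g\in H$. So there are at least $\frac12(2/\sqrt3)^n$ distinct elements to sort. Since $\log(2/\sqrt3)>48\epsilon$, for large $n$ some class has more than $4n+1$ elements.

Fix $f$ in this class, with data $p$ and $L$. For every $f'$ in the class, the map $L^{-1}(f'-p)$ is within $o(\rho)$ of the identity on $B_\rho$. In particular its image contains $B_{3\rho/4}$. It follows that $\|f^{-1}f'\|_{\rho/2}=o(\rho)$.

The elements $f^{-1}f'$ have word length at most $2n$. A cyclic subgroup of $H$ contains at most $4n+1$ such words, and Abelian subgroups of $H$ are cyclic. So two of these elements, $a_0$ and $b_0$, do not commute. Fix $n$ so large that $\|a_0\|_{2R}$ and $\|b_0\|_{2R}$ are at most $R/16$, where $R=\rho/4$.

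\subsection{Iterated commutators}

Put $a_{j+1}=[a_j,b_j]$ and $b_{j+1}=[a_j^{-1},b_j]$. If $a_j$ and $b_j$ do not commute, they form a free basis of the subgroup they generate. In this basis $a_{j+1}$ and $b_{j+1}$ are cyclically reduced words of length four, and they are neither equal nor inverse to each other. So they do not commute either.

Let $\delta_j=2^{-j-1}R$ and $R_j=R+2\delta_j$, so that $R_0=2R$ and $R_{j+1}=R_j-\delta_j$. By Lemma \ref{comm}(2) and induction, $\|a_j\|_{R_j}$ and $\|b_j\|_{R_j}$ are at most $\delta_j/8$. Hence $\|a_j\|_R$ and $\|b_j\|_R$ tend to $0$.\qed

\section{Proofs of Theorem \ref{fatou} and Proposition \ref{closed}}\label{sec:fatou}

The group $\Gamma$ descends to a non-elementary group on the minimal model of $X$ \cite{CDsurvey}. Both conclusions of Theorem \ref{fatou} lift from the minimal model, since the exceptional divisor is invariant and nowhere dense. So we assume that $X$ is an Abelian, K3 or Enriques surface. Then $K_X^{\otimes2}$ has a nowhere vanishing section $\eta$, unique up to a scalar, and $\eta$ defines the canonical volume.

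\subsection{Outline}
On a Fatou component $U$, a free subgroup $H$ of $\Gamma$ acts as a dense subgroup of a compact simple Lie group $G$. The boundary of $U$ carries a neutral measure. So near a suitable boundary point $x$ we have elements of $H$ close to the identity. Using products of their commutators, we approximate every element of $G$ near the identity, while staying close to the identity on a fixed ball about $x$. This forces $x\in U$.

\subsection{The compact group}

Suppose that the Fatou set is not empty. Choose a non-Abelian free group $H_0<\Gamma$ which embeds in $GL(H^2(X;\Z))$. After replacing it by its commutator subgroup, we may assume that $H_0$ preserves $\eta$.

Consider the pairs $(H,U)$, where $H$ is a non-Abelian subgroup of $H_0$ and $U$ is an $H$-invariant component of the Fatou set of $H$. Such pairs exist, because a Fatou component of $H_0$ has positive volume and hence a finite orbit.

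Let $G$ be the closure of $H$ in the space of holomorphic maps $U\to X$. It is compact. A limit $g=\lim g_n$ of elements of $H$ preserves the volume form, so it is a local biholomorphism. For $y\in U$ we therefore have $g(y)\in g_n(U)=U$ for large $n$. Any limit of the maps $g_n^{-1}$ is an inverse of $g$. So $G$ is a compact subgroup of $\aut(U)$. It is a Lie group acting smoothly \cite{BM}, and $H$ embeds in it.

Choose the pair so that $\dim G$ is minimal. Replacing $H$ by a subgroup of finite index does not change the Fatou set, so we may assume that $G$ is connected.

\begin{lemma}\label{simple}
Every non-Abelian subgroup of $H$ is dense in $G$, and the Lie algebra $\g$ of $G$ is simple.
\end{lemma}

\begin{proof}
Let $H'<H$ be non-Abelian, and let $U'\supset U$ be its Fatou component. Restriction to $U$ identifies the compact group of $(H',U')$ with the closure of $H'$ in $G$. By minimality this closure is $G$. In particular $[H,H]$ is dense, so $\g$ is semisimple, and it is non-zero because $H$ is infinite.

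View $\g$ as an algebra of holomorphic vector fields on $U$. They preserve any local holomorphic $2$-form $\Theta$ with $\Theta^2=\eta$. Suppose that $\g=\g_1\oplus\g_2$ with non-zero ideals, and fix a non-zero $\zeta\in\g_2$. For $\xi\in\g_1$, the function $\Theta(\xi,\zeta)$ is locally constant, because $\xi$ and $\zeta$ commute and preserve $\Theta$. So for $\xi,\xi'\in\g_1$,
\[
\Theta([\xi,\xi'],\zeta)=\xi\cdot\Theta(\xi',\zeta)-\Theta(\xi',[\xi,\zeta])=0 .
\]
Since $\g_1=[\g_1,\g_1]$, every $\xi\in\g_1$ has the form $u\zeta$ where $\zeta\neq0$. Here $\zeta\cdot u=0$, as $[\zeta,\xi]=0$. Fields of this form commute with each other, so $\g_1$ is Abelian. This is a contradiction.
\end{proof}

We have $U\neq X$, because $H$ has infinite image in $GL(H^2(X;\Z))$. Take points $y_k\in U$ which converge to a point of $\partial U$, and a tangent line at each $y_k$. Push the Haar measure of $G$ forward to the orbit of this line, and let $\hat\nu$ be a limit of the resulting measures on $\PP(TX)$. It is $H$-invariant. Since $G$ is compact, the orbits $Gy_k$ leave every compact subset of $U$. So the projection of $\hat\nu$ is carried by $\partial U$.

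Apply Proposition \ref{small} to a subgroup of $H$ of rank two. We get a point $x\in\partial U$, a chart centred at $x$, a radius $R$, and non-commuting pairs $a_j,b_j\in H$ with
\[
\|a_j\|_R\to0,\qquad\|b_j\|_R\to0 .
\]
The set $B_R\cap U$ is open and non-empty. Hence $a_j$ and $b_j$ also tend to the identity in $G$.

\subsection{Frames}

Fix an invariant Euclidean norm on $\g$ and an orthonormal basis $Y_1,\dots,Y_d$. For $g\in G$, let $|g|$ be its distance to the identity. When the elements involved are close to the identity, the Campbell--Hausdorff formula gives
\begin{align}
\Big|\log(g_1\cdots g_n)-\sum\log g_i\Big|&\le C\Big(\sum|g_i|\Big)^2,\label{bch1}\\
\big|\log[g,h]-[\log g,\log h]\big|&\le C|g||h|(|g|+|h|).\label{bch2}
\end{align}
In \eqref{bch1} we assume that $\sum|g_i|$ is small, and $C$ does not depend on $n$.

\begin{lemma}\label{round}
Given $N$ and $C_0$, there is $C_1$ with the following property. Let $s\le1/C_1$, and let $w_1,\dots,w_N\in G$ satisfy $|w_i|\le C_0s$. Suppose that each $Y\in\g$ is a linear combination of the $\log w_i$ with coefficients of modulus at most $C_0|Y|/s$. Then for $|Y|\le1/C_1$ there is a product $w$ of at most $C_1|Y|/s$ of the elements $w_i^{\pm1}$ such that
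\[
|\log w-Y|\le C_1(s+|Y|^2).
\]
\end{lemma}

\begin{proof}
Round the coefficients towards zero to integers $n_i$. Take $w=\prod w_i^{n_i}$ and use \eqref{bch1}.
\end{proof}

Fix a small $\theta>0$. A \emph{$t$-frame} is a $d$-tuple $(g_i)$ of elements of $H$ with $|\log g_i-tY_i|\le\theta t$. The vectors $Y_i$ span $\g$, and so do the brackets $[Y_i,Y_j]$. By \eqref{bch2}, if $\theta$ and $t_0$ are small enough, Lemma \ref{round} applies to the following two families, with a constant $C_1$ depending only on $G$:
\begin{itemize}
\item a $t$-frame with $t\le t_0$, taking $s=t$;
\item the commutators $[g_i,h_j]$ of a $t$-frame and a $t'$-frame with $t,t'\le t_0$, taking $s=tt'$.
\end{itemize}
Put $M=2C_1/\theta$ and $K=C_1M$. Decrease $t_0$ so that $Mt_0\le\min(1/2,\theta/(2C_1))$. Applying the lemma to the second family with $Y=Mtt'Y_l$ gives:
\begin{equation}\label{mult}
\parbox{0.85\textwidth}{from a $t$-frame $(g_i)$ and a $t'$-frame $(h_j)$ with $t,t'\le t_0$, we get an $Mtt'$-frame whose entries are products of at most $K$ elements $[g_i,h_j]^{\pm1}$.}
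\end{equation}

\begin{lemma}\label{base}
For every $c>0$, there are $t_1\le t_0$ and a $t_1$-frame whose entries satisfy $\|g_i\|_{R/2}\le c$.
\end{lemma}

\begin{proof}
Fix $j$ with $\|a_j\|_R,\|b_j\|_R\le R/(10d)$. Let $W$ be the set of words of length at most $d$ in $a_j^{\pm1}$ and $b_j^{\pm1}$. By Lemma \ref{simple}, the group $\langle a_j,b_j\rangle$ acts irreducibly on $\g$. So for each unit vector $Y$, the vectors $\mathrm{Ad}(\gamma)Y$ with $\gamma\in W$ span $\g$. By compactness, they do so uniformly in $Y$.

Hence Lemma \ref{round} applies to the conjugates $\gamma a_k\gamma^{-1}$, $\gamma\in W$, with $s=|a_k|>0$ and with a constant $C_1'$ independent of $k$. Put $t_1=2C_1's/\theta$. For large $k$ we get a $t_1$-frame whose entries are products of a bounded number of these conjugates and their inverses. Each $\gamma^{-1}$ maps $B_{3R/4}$ into $B_R$, so $\|\gamma a_k\gamma^{-1}\|_{3R/4}\to0$ as $k\to\infty$. Also $t_1\to0$. Now use Lemma \ref{comm}(1).
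\end{proof}

Put $c=R/(3000K)$, and take the frame given by Lemma \ref{base} for $c/2$. Define $t_k$ by $Mt_k=(Mt_1)^k$, so that $t_k\le t_0$ and $t_{p+q}=Mt_pt_q$. Put
\[
c_k=\frac{c}{2^kk^2},\qquad\delta_k=\frac R{8k^2},\qquad R_1=\frac R2,\qquad R_k=R_{k-1}-2\delta_k .
\]
Then $R_k>R/4$ for all $k$.

\begin{lemma}\label{allscales}
For every $k\ge1$, there is a $t_k$-frame whose entries satisfy $\|g_i\|_{R_k}\le c_k$.
\end{lemma}

\begin{proof}
The case $k=1$ is our choice. For $k\ge2$, apply \eqref{mult} to the frames of indices $p=\lfloor k/2\rfloor$ and $q=\lceil k/2\rceil$. We have $k/3\le p\le q\le k-1$, so $c_p,c_q\le9c/k^2\le\delta_k/8$. By Lemma \ref{comm}(2), each commutator is within $4c_pc_q/\delta_k$ of the identity on $B_{R_{k-1}-\delta_k}$. Moreover
\[
K\cdot\frac{4c_pc_q}{\delta_k}\le\frac{2592\,Kc}{R}\,c_k\le c_k\le\delta_k .
\]
So Lemma \ref{comm}(1) gives the bound on $B_{R_k}$.
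\end{proof}

\subsection{The Fatou set is empty}

The ratio $t_k/t_{k+1}$ is constant, and $t_k^2=o(t_{k+1})$. Let $k$ be large, and let $g\in G$ satisfy $|g|\le4C_1t_k$. Apply Lemma \ref{round} to the $t_{k+1}$-frame and to $Y=\log g$. We get a product $h$ of at most $N_0$ entries of this frame and their inverses, with
\[
|h^{-1}g|\le4C_1t_{k+1}.
\]
The number $N_0$ does not depend on $k$ or $g$.

Choose $k_0$ large, with $N_0\sum_{k>k_0}c_k\le R/8$, and let $\mathcal N=\{g\in G:|g|<4C_1t_{k_0}\}$. Iterating the last step, we write each $g\in\mathcal N$ as the limit in $G$ of elements $h_{k_0+1}\cdots h_k$ of $H$. By Lemmas \ref{allscales} and \ref{comm}(1), all these elements map $B_{R/8}$ into $B_{R/4}$.

Now let $g\in H\cap\mathcal N$. By Montel's theorem, a subsequence of the approximating elements converges on $B_{R/8}$. The limit agrees with $g$ on the non-empty open set $B_{R/8}\cap U$, and hence on all of $B_{R/8}$. So $g$ maps $B_{R/8}$ into the closure of $B_{R/4}$. Thus $H\cap\mathcal N$ is locally equicontinuous on $B_{R/8}$.

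Since $H$ is dense and $G$ is compact, $H$ is a finite union of sets $\gamma(H\cap\mathcal N)$ with $\gamma\in H$. So $B_{R/8}$ lies in the Fatou set of $H$. This ball is connected and meets $U$, so it is contained in $U$. This contradicts $x\in\partial U$. Hence the Fatou set of $\Gamma$ is empty.

\subsection{Dense orbits}

The next lemma adapts to groups an argument which Dinh and Sibony \cite{DS} and Moncet \cite{Mo} use for a single automorphism.

\begin{lemma}\label{brody}
Let $V$ be a non-empty $\Gamma$-invariant open set. The closure of $V$ contains an entire curve $\psi$, not contained in $D$, such that $\psi^*T_f=0$ whenever $T_f$ vanishes on $V$.
\end{lemma}

\begin{proof}
On our surfaces, an irreducible curve of negative self-intersection is a smooth rational $(-2)$-curve. So Lemma \ref{null} shows that $D$ can be contracted, by a morphism $\pi:X\to X_0$, to rational double points of a projective surface. Near such a point, $X_0$ is a quotient of a ball in $\C^2$ by a finite group acting freely away from $0$. The volume lifts to a smooth volume form on this ball.

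Let $B\subset V\setminus D$ be a ball. We claim that the maps $\pi\circ g$, $g\in\Gamma$, do not form a normal family on $B$. Suppose that they do. The Fatou set is empty, so there is a sequence $g_n$ such that $\pi\circ g_n$ converges on $B$ while $g_n$ does not. The limit must then send some $y\in B$ to a singular point.

The maps $\pi\circ g_n$ avoid the singular points, so near $y$ they lift to bounded maps into $\C^2\setminus\{0\}$. A limit of these lifts preserves volume, so it is a local biholomorphism, and it sends $y$ to $0$. Then the lifts themselves take the value $0$ for large $n$. This contradiction proves the claim.

Brody's reparametrization lemma now gives an entire curve in $X_0$ which is a locally uniform limit of maps $\pi\circ\phi_n$, where the $\phi_n$ are holomorphic discs in $V$. It lifts to an entire curve $\psi$ in $X$ which is not contained in $D$. Away from the discrete set $\psi^{-1}(D)$ we have $\phi_n\to\psi$, so $\psi(\C)\subset\overline V$. If $T_f$ vanishes on $V$, then the local potentials of $\psi^*T_f$ are continuous, and harmonic away from a discrete set. So they are harmonic.
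\end{proof}

\begin{proof}[Proof of Proposition \ref{closed}]
Let $Z$ be the closed invariant set. By Proposition \ref{entire}(2), it contains the support of $T_f$ for every loxodromic $f\in\Gamma$. If $V=X\setminus Z$ were non-empty, Lemma \ref{brody} would give an entire curve which contradicts Proposition \ref{entire}(1).
\end{proof}

Finally, let $O$ be a non-empty open set. By Lemma \ref{brody} and Proposition \ref{closed}, the invariant open set $\Gamma O$ is dense. The points with dense orbit are those which lie in $\Gamma O$ for every $O$ in a countable basis. By Baire's theorem they form a dense $G_\delta$ set. This completes the proof of Theorem \ref{fatou}.\qed

\begin{thebibliography}{BEFR}

\bibitem[AV]{AV} A. Avila and M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).

\bibitem[BLS]{BLS} E. Bedford, M. Lyubich and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. IV}, Invent. Math. 112 (1993).

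\bibitem[BZ]{BZ} T. B\'enard and Z. Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.

\bibitem[BM]{BM} S. Bochner and D. Montgomery, \emph{Locally compact groups of differentiable transformations}, Ann. of Math. 47 (1946).

\bibitem[BEFR]{BEFR} A. Brown, A. Eskin, S. Filip and F. Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, arXiv:2502.14042.

\bibitem[Ca]{Ca} S. Cantat, \emph{Dynamics of automorphisms of compact complex surfaces}, in Frontiers in Complex Dynamics, Princeton Math. Ser. 51 (2014).

\bibitem[CD1]{CD} S. Cantat and R. Dujardin, \emph{Random dynamics on real and complex projective surfaces}, J. Reine Angew. Math. 802 (2023).

\bibitem[CD2]{CDinv} S. Cantat and R. Dujardin, \emph{Invariant measures for large automorphism groups of projective surfaces}, preprint hal-03371645.

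\bibitem[CD3]{CDhyp} S. Cantat and R. Dujardin, \emph{Hyperbolicity for large automorphism groups of projective surfaces}, J. \'Ec. polytech. Math. 12 (2025); arXiv:2211.02418.

\bibitem[CD4]{CDsurvey} S. Cantat and R. Dujardin, \emph{Dynamics of automorphism groups of projective surfaces: classification, examples and outlook}, arXiv:2310.01303.

\bibitem[Cao]{Cao} J. Cao, \emph{Dynamics on projective K3 surfaces: Herman rings}, arXiv:2609.38013.

\bibitem[Ch]{Ch} E. M. Chirka, \emph{Variations of Hartogs' theorem}, Proc. Steklov Inst. Math. 253 (2006).

\bibitem[Cr]{Cr} H. Crauel, \emph{Non-Markovian invariant measures are hyperbolic}, Stochastic Process. Appl. 45 (1993).

\bibitem[DN]{DN} C. Dawson and M. Nielsen, \emph{The Solovay--Kitaev algorithm}, Quantum Inf. Comput. 6 (2006).

\bibitem[DMR]{DMR} G. De Philippis, A. Marchese and F. Rindler, \emph{On a conjecture of Cheeger}, in Measure Theory in Non-Smooth Spaces, De Gruyter (2017).

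\bibitem[De]{De} B. Deroin, \emph{The Poisson boundary of a locally discrete group of diffeomorphisms of the circle}, arXiv:1103.0998.

\bibitem[DS]{DS} T.-C. Dinh and N. Sibony, \emph{Green currents for holomorphic automorphisms of compact K\"ahler manifolds}, J. Amer. Math. Soc. 18 (2005).

\bibitem[DK]{DK} D. Dolgopyat and R. Krikorian, \emph{On simultaneous linearization of diffeomorphisms of the sphere}, Duke Math. J. 136 (2007).

\bibitem[EG]{EG} A. Eremenko and A. Gabrielov, \emph{Tangencies between holomorphic maps and holomorphic laminations}, arXiv:0804.3326.

\bibitem[FT]{FT} S. Filip and V. Tosatti, \emph{Gaps in the support of canonical currents on projective K3 surfaces}, J. Geom. Anal. 34 (2024).

\bibitem[Gh]{Gh} \'E. Ghys, \emph{Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e}, Bol. Soc. Brasil. Mat. 24 (1993).

\bibitem[HKR]{HKR} S. Hurtado, A. Kocsard and F. Rodriguez Hertz, \emph{The Burnside problem for $\mathrm{Diff}_\omega(S^2)$}, Duke Math. J. 169 (2020).

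\bibitem[Jo]{Jo} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem[Ke]{Ke} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959).

\bibitem[LQ]{LQ} P.-D. Liu and M. Qian, \emph{Smooth ergodic theory of random dynamical systems}, Lecture Notes in Math. 1606 (1995).

\bibitem[Mo]{Mo} A. Moncet, \emph{Sur la dynamique des diff\'eomorphismes birationnels des surfaces alg\'ebriques r\'eelles: ensemble de Fatou et lieu r\'eel}, Math. Z. (2013).

\bibitem[Ne]{Ne} A. Nerri\`ere, \emph{Random dynamics of plane polynomial automorphisms}, arXiv:2605.02459.

\bibitem[Ro]{Ro} M. Roda, \emph{Classifying hyperbolic ergodic stationary measures on compact complex surfaces with large automorphism groups}, arXiv:2410.18350.

\bibitem[Si]{Si} J. Siciak, \emph{Separately analytic functions and envelopes of holomorphy of some lower dimensional subsets of $\C^n$}, Ann. Polon. Math. 22 (1969).

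\end{thebibliography}

\end{document}
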